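# Large Genus Volumes of Cubic, Quartic and Sextic Differentials and Vertex Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Masur–Veech volumes of strata of cubic, quartic and sextic differentials, which govern the number of triangulations and quadrangulations with prescribed curvature. We write the corresponding sums over partitions as correlation functions of a lattice vertex algebra, and evaluate their limit by a Riemann–Hilbert problem. This gives a closed formula for the volume of every stratum in which some cone angle is not a multiple of $2\pi$. From it we determine the large genus asymptotics of these volumes, uniformly in the number and the orders of the zeros.

## 1. Introduction

Fix $t\in\{3,4,6\}$, and let $(t_1,t_2,t_3)$ be $(3,3,3)$, $(4,4,2)$ or $(6,3,2)$, so that $t_1=t$ and $\sum 1/t_c=1$. Let $k=(k_1,\dots,k_n)$ be positive integers different from $t$. Denote by $N_k(d)$ the number of connected degree $d$ covers of the sphere with three branch points and profiles
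$$(k_1,\dots,k_n,t,\dots,t),\qquad (t_2,\dots,t_2),\qquad (t_3,\dots,t_3).$$
The $n$ exceptional points are labelled, and each cover has weight $1/|\mathrm{Aut}|$.

For $t=6$ these covers are the triangulations with $d/3$ faces whose vertices of degree other than $6$ have degrees $k_1,\dots,k_n$. For $t=4$ they are quadrangulations with $d/4$ faces. For $t=3$ they are face-bicoloured triangulations, with exceptional degrees $2k_i$. In each case they are the lattice points in the stratum of $t$-differentials with orders $k_i-t$.

Put $m_i=k_i/t$. The genus $g$ and the dimension $D$ of the stratum satisfy
$$D=m_1+\dots+m_n=2g-2+n.$$
We assume throughout that some $k_i$ is not divisible by $t$, since otherwise the count is dominated by translation surfaces. The Masur–Veech volume, normalized by counting lattice points as in [Eng, KN], is
$$\mathrm{Vol}(k)=\lim_{x\to\infty}x^{-D}\sum_{d\le x}N_k(d).$$

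For Abelian and quadratic differentials, Eskin and Okounkov [EO01, EO06] computed volumes from the quasimodularity of sums over partitions, building on [BO]. The large genus asymptotics in the Abelian case was found in [CMZ] for the principal strata and in [Agg20, CMSZ] for all strata. The quadratic analogue was conjectured in [ADGZZ] and proved for the principal strata in [Agg21].

Much less is known for $t=3,4,6$. Genus zero is treated in [Thu, ES]. Engel [Eng] proved quasimodularity in all genera, using weights supported on partitions with empty $t$-core. Koziarz and Nguyen [KN] proved a rationality theorem when no $k_i$ is divisible by $t$, and recursions from intersection theory appear in [Sau, MP]. Recently Yang [Y] obtained a closed formula for the $n$-point function of $t$-cores, and noted how few such formulas are available. We ask the same question for the sums that count tilings. To our knowledge, neither a closed formula nor the large genus behaviour of $\mathrm{Vol}(k)$ was known. Our main result is the following.

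**Theorem 1.1** (=Theorem 5.1)**.** *Let $n_-$ be the number of poles, that is, of indices with $k_i<t$. Uniformly over all $k$ with $n_-\le g^{1/(t+1)}$,*
$$\mathrm{Vol}(k)=\frac{2\sin(\pi/t)}{\pi D}\cdot\frac1{k_1\cdots k_n}\Big(1+O\big(g^{-1/(t+1)}\big)\Big)\qquad(g\to\infty).$$
*If $n_-$ is bounded, the relative error is $O(1/g)$.*

For example, the number of triangulations with at most $F$ faces and exceptional degrees $k_i$ is asymptotic to $\mathrm{Vol}(k)(3F)^D$, and in large genus $\mathrm{Vol}(k)\sim1/(\pi Dk_1\cdots k_n)$.

Theorem 1.1 rests on a formula valid in every genus. Let $r$ be the number of $k_i$ divisible by $t$, and let $z_i$ be commuting variables with $z_i^2=0$.

**Theorem 1.2** (=Theorem 4.1)**.** *We have*
$$\mathrm{Vol}(k)=\frac{(-1)^r}{D!\,k_1\cdots k_n}\,[z_1\cdots z_n]\log\Big\langle\exp\Big(\sum_{t\nmid k_i}z_i\,x(y)^{m_i}B_{k_i}\Big)\exp\chi(y)\Big\rangle_\Omega .$$
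*The elements $B_k$ and the highest weight functional $\langle\ \rangle_\Omega$ are defined in Section 2, and the series $x(y)$, $\chi(y)$ in (4.1) and (3.3).*

The right hand side is a finite sum. It also shows that $\mathrm{Vol}(k)\in\mathbb Q\cdot(\pi\cot\frac\pi t)^{D-r}$, which extends the theorem of [KN] to $r>0$ (Corollary 5.4).

Several of our tools come from elsewhere. We use nested contours as in [BC], discrete Riemann–Hilbert problems as in [Bor], and the root lattice of an orbifold line as in [MST]. The idea of isolating one large block goes back to [Agg20].

Section 2 collects the algebraic preliminaries. Section 3 rewrites the partition sums and finds their limit. Section 4 proves Theorem 1.2, and Section 5 proves Theorem 1.1 and gives examples.

## 2. Preliminaries

In this section, we recall the Frobenius formula and set up the Lie algebras used later.

### 2.1. Schur functions

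Write $f[e]$ for the value of a symmetric function $f$ at $p_e=1$, $p_j=0$ $(j\ne e)$, and put $\partial_k=\partial/\partial p_k$. Let $Z_k=\sum_dN_k(d)q^d$, and let $Z_k^\bullet$ count possibly disconnected covers. The Frobenius formula and the exponential formula give
$$Z^\bullet_k=\sum_\lambda q^{|\lambda|}\,\frac{(\partial_{k_1}\cdots\partial_{k_n}s_\lambda)[t_1]\;s_\lambda[t_2]\;s_\lambda[t_3]}{s_\lambda[1]},\qquad \sum_Jz_J\frac{Z^\bullet_{k_J}}{Z^\bullet_\emptyset}=\exp\sum_{J\ne\emptyset}z_JZ_{k_J}.\tag{2.1}$$
Here $J\subset\{1,\dots,n\}$, $z_J=\prod_{i\in J}z_i$ and $k_J=(k_i)_{i\in J}$.

### 2.2. Fermions and a root lattice

Take invertible symbols $\psi^0$ and $\psi^c_a$ $(c=1,2,3;\ a\in\mathbb Z/t_c)$, with distinct symbols anticommuting. Their degrees $e^0,e^c_a$ form an orthogonal basis of a lattice in which $(e^c_a,e^c_a)=1$ and $(e^0,e^0)=-1$. Write $\psi_a=\psi_a^1$, and let $\alpha_a$ be the degree of
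$$E_a=\psi^1_a\psi^2_a\psi^3_a\psi^0\qquad(a\in\mathbb Z/t).$$
The number $c(d)=(\alpha_d,\alpha_0)$ is $2$ for $d\equiv0$, is $-1$ for $d\equiv\pm1$, and is $0$ otherwise. The degree $\delta=\sum\alpha_a$ of $\mathsf Z=E_{t-1}\cdots E_1E_0$ is a null vector. For monomials $X_i$ of degrees $\gamma_i$, put
$$\langle X_1(u_1)\cdots X_m(u_m)\rangle=\epsilon(X_1\cdots X_m)\prod_{i<j}(u_i-u_j)^{(\gamma_i,\gamma_j)}.\tag{2.2}$$
Here $\epsilon$ is linear, $\epsilon(\mathsf Z^j)=1$ for $j\in\mathbb Z$, and $\epsilon$ vanishes in degrees outside $\mathbb Z\delta$.

Let $\mathbb L$ be spanned by the $\alpha_a$ and the $e^1_a-e^1_b$. It is even and orthogonal to $\delta$, and the ambient lattice is Lorentzian. Hence $\mathbb L/\mathbb Z\delta$ is a positive definite root lattice. The element $\mathsf Z$ commutes with monomials of degree in $\mathbb L$, and we set it equal to $1$.

We use the Frenkel–Kac construction [FK] in the following form. The space $(\mathbb L/\mathbb Z\delta)\otimes\mathbb C$ and the monomials whose degree is a root span a semisimple Lie algebra $\mathfrak g$. For root monomials, $[X,X']=XX'$ if $(\gamma,\gamma')=-1$, while $[X,X^{-1}]=\gamma$ and $(X,X^{-1})=1$. The functions (2.2) are the vacuum correlation functions of the level one currents of $\mathfrak g$. In particular
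$$\Big\langle X(u)\prod_iX_i(u_i)\Big\rangle=\sum_i\Big\langle\Big(\frac{(X,X_i)}{(u-u_i)^2}+\frac{[X,X_i](u_i)}{u-u_i}\Big)\prod_{j\ne i}X_j(u_j)\Big\rangle.\tag{2.3}$$
Moreover $X_{-1}^2|0\rangle=0$ for every root vector $X$.

The $E_a^{\pm1}$ generate a subalgebra $\mathfrak{sl}_t$, in which $E_a$ is the matrix unit in position $(a+1,a)$. We need the elements
$$\Lambda=\sum_aE_a,\qquad \Omega=-\frac1t\sum_{j=1}^{t-1}\Lambda^j,\qquad \varpi=\sum_{a=0}^{t-1}\frac at\alpha_a,\qquad B_k=\sum_a\psi_{a-k}\psi_a^{-1}\quad(t\nmid k).$$
Powers of $\Lambda$ are matrix powers, so $\Lambda^t=1$. As matrices, $\varpi=\mathrm{diag}(1,0,\dots,0)-1/t$ and $\Omega=1/t-\Pi$, where $\Pi$ projects onto the fixed line of $\Lambda$. Thus $\Omega$ is conjugate to $-\varpi$. The $B_k$ commute with each other.

### 2.3. The twisted loop algebra

Let $\widehat{\mathfrak g}=\mathfrak g((u^{-1}))\oplus\mathbb C$, with
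$$[Xf,X'f_1]=[X,X']ff_1+(X,X')\operatorname{Res}f'f_1,$$
where $\operatorname{Res}$ takes the coefficient of $u^{-1}$. Inside a correlation function, the *mode* $Xf$ stands for $\operatorname{Res}f(u)X(u)$. A word in modes is evaluated by expanding in $|u_1|\gg|u_2|\gg\cdots$. A loop $G$ acts by
$$\widehat{\mathrm{Ad}}(G)Y=\mathrm{Ad}(G)Y+\operatorname{Res}(G^{-1}G',Y).$$

The shift $\psi^c_a\mapsto\psi^c_{a+1}$ induces an automorphism of $\mathfrak g$. Its fixed subalgebra $\mathfrak k$ contains $\Lambda^j$ and $B_k$.

**Lemma 2.1.** *The eigenvalues of $\operatorname{ad}\Omega$ lie in $[-1,1]$ on $\mathfrak g$, and in $(-1,1)$ on $\mathfrak k$.*

*Proof.* A root outside $\mathfrak{sl}_t$ pairs to $0$ or $\pm1$ with all roots of $\mathfrak{sl}_t$. It therefore restricts to a weight of an exterior power of $\mathbb C^t$, and its pairing with $\varpi$ lies in $(-1,1)$. So the eigenvalues $\pm1$ of $\operatorname{ad}\Omega$ occur only in $\mathfrak{sl}_t$. There the shift is conjugation by $\Lambda$, and its fixed vectors commute with $\Omega$. ∎

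The *twisted loop algebra* consists of scalars and series of elements $Xy^d$, of *degree* $d$, where $X$ lies in the eigenspaces of $\operatorname{ad}\Omega$ with eigenvalue in $d+\mathbb Z$. The bracket is as above. Since $e^{2\pi i\Omega}=e^{-2\pi i\varpi}$, the map $\widehat{\mathrm{Ad}}(y^\varpi)$ identifies it with $\widehat{\mathfrak g}$. It contains $B_ky^{k/t}$, because $(\varpi,e^1_b-e^1_a)=(b-a)/t$ for $0\le a,b<t$.

Let $\widehat{\mathfrak k}$ be the part with $X\in\mathfrak k$. By the Poincaré–Birkhoff–Witt theorem, there is a unique functional $\langle\ \rangle_\Omega$ on words in $\widehat{\mathfrak k}$ that respects the brackets and satisfies $\langle1\rangle_\Omega=1$ and
$$\langle Y\cdots\rangle_\Omega=0\ \ (\deg Y<0),\qquad\langle\cdots Y\rangle_\Omega=0\ \ (\deg Y>0),\qquad\langle\cdots Xy^0\rangle_\Omega=-(\Omega,X)\langle\cdots\rangle_\Omega.\tag{2.4}$$

## 3. The partition sum and its relation with a Riemann–Hilbert problem

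In this section, we express (2.1) through the fields of Section 2 and compute the limit $q=e^{-h}\to1$.

### 3.1. The partition sum as a correlation function

For $l\in\mathbb Z$, let $\mathrm{sg}(l)$ be $1$ if $l\ge0$ and $-1$ otherwise. Put
$$W_l=\prod_j(l-j)^{-c(l-j)},$$
where $0\le j<l$ if $l\ge0$, and $l<j<0$ if $l<0$. For a finite set $S\subset\mathbb Z$, put
$$\mathbf E_S=\prod_{l\in S}W_lE_l^{\mathrm{sg}(l)}(l),\qquad P_j=h\sum_{l\in S}\mathrm{sg}(l)(hl)^j.$$
Let $V(y)=y+\sigma(y)$, where $\sigma$ is a polynomial with nilpotent coefficients. Define
$$\mathbb E_V[\,\cdot\,]=\text{const}\cdot\sum_S e^{-\sum_{l\in S}\mathrm{sg}(l)V(hl)}\,\langle\,\cdot\ \mathbf E_S\rangle,\qquad\mathbb E_V[1]=1.$$

By (2.3), a correlation function of $m$ fixed basis currents at points at least $1/4$ apart is at most $C^mm!$. Also $W_l=O(1+|l|)$ and $|S|^2=O(1+\sum_S|l|)$. Hence these sums converge absolutely for currents, modes and polynomials in the elements of $S$. They may be expanded term by term as $u_i\to i\infty$.

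For $0\le a,a'<t$ with $a'\equiv a-k$, let
$$\pi_{a,k}(u)=(u-a)(u-a-t)\cdots(u-k-a'+t).$$
This is monic of degree $(k+a'-a)/t$. Set
$$O_k=\sum_a\operatorname{Res}\ \pi_{a,k}(u)\,\psi_{a-k}(u-k)\,\psi_a^{-1}(u).$$

**Proposition 3.1.** *We have $k_1\cdots k_n\,Z_k^\bullet/Z^\bullet_\emptyset=\mathbb E_y[O_{k_1}\cdots O_{k_n}]$.*

*Proof.* Let $M\ge\ell(\lambda)$ be a multiple of $t$, and put $l_i=\lambda_i-i+M$. By the Jacobi–Trudi formula, $s_\lambda=\det(\mathsf h_{l_i-M+j})$. The operator $k\partial_k$ acts on this determinant by $\sum_i(l_i\mapsto l_i-k)$.

Let $l!_e$ be the product of $l-j$ over $0\le j<l$ with $j\equiv l\bmod e$. Then $\mathsf h_{l-j}[e]$ vanishes unless $l\equiv j\bmod e$. In that case it is $1/l!_e$ times a monic polynomial in $l$ of degree $\lfloor j/e\rfloor$. So $s_\lambda[t_c]\prod l_i!_{t_c}$ is, up to sign, a product of $t_c$ Vandermonde determinants, as in (2.2) for the fields $\psi^c_{l_i}(l_i)$. Likewise $1/s_\lambda[1]$ corresponds to the fields $\psi^0(l_i)$. The signs are fixed by antisymmetry in the $l_i$ and by the case $\lambda=\emptyset$.

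For $l\equiv a$ we have $\pi_{a,k}(l)=l!_t/(l-k)!_t$, which is zero if $l<k$. So the residue of $O_k$ at $u=l_i$ performs the substitution $l_i\mapsto l_i-k$ in the first factor. Evaluating the innermost residue first, we see that $k_1\cdots k_n$ times the coefficient of $q^{|\lambda|}$ attached to $\lambda$ in (2.1) equals
$$\prod_iW_{l_i}\cdot\langle O_{k_1}\cdots O_{k_n}E_{l_1}(l_1)\cdots E_{l_M}(l_M)\rangle.$$

Now write $M=M_0+M_1$, with $M_0$ a large multiple of $t$ and $M_1\in t\mathbb Z$. Let $S+M_0$ be the symmetric difference of $\{l_i\}$ and $\{0,\dots,M_0-1\}$. A field $E_l(l)$ is removed from a product by inserting $\lim_{u\to l}(u-l)^2E_l^{-1}(u)$.

By (2.2), the fields at $0,\dots,M_0-1$ and their weights can then be deleted, at the cost of multiplying every other field of degree $\gamma$ at $u$ by $\prod_{0\le j<M_0}(u-j)^{(\gamma,\alpha_j)}$. This turns $W_l^{\pm1}$ into $W_{l-M_0}$ and $\pi_{a,k}(u)$ into $\pi_{a,k}(u-M_0)$. The expression therefore equals $\langle O_{k_1}\cdots O_{k_n}\mathbf E_S\rangle$.

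Every $S$ with a nonzero contribution comes from exactly one pair $(\lambda,M_1)$, and $\sum_S\mathrm{sg}(l)\,l=|\lambda|+\binom{M_1}2$. The sum over $M_1$ gives a positive factor, which cancels in the ratio. ∎

### 3.2. The Ward identity

**Lemma 3.2.** *Let $\Psi(u)$ be a meromorphic $SL_t$-valued function, holomorphic off $\mathbb Z$ and of polynomial growth away from $\mathbb Z$. Suppose it has an asymptotic expansion $1+O(1/u)$ in a sector around $i\infty$, and that*
$$\exp\Big(-\frac{W_le^{-\mathrm{sg}(l)V(hl)}E_l^{\mathrm{sg}(l)}}{u-l}\Big)\Psi(u)\tag{3.1}$$
*is holomorphic at each $l\in\mathbb Z$. Then*
$$\mathbb E_V\Big[\prod_iX_i(u_i)\Big]=\Big\langle\prod_i\Big(\big(\mathrm{Ad}\,\Psi(u_i)^{-1}X_i\big)(u_i)-\big(\Psi'\Psi^{-1}(u_i),X_i\big)\Big)\Big\rangle.\tag{3.2}$$
*Hence $\mathbb E_V$ of a word in modes is the vacuum value of its image under $\widehat{\mathrm{Ad}}(\Psi^{-1})$.*

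*Proof.* Consider the currents $X^\sharp(u)=(\mathrm{Ad}\,\Psi(u)X)(u)+(\Psi^{-1}\Psi',X)$. They have the same operator products as the $X(u)$.

The sum over $S$ inserts at each site $l$ a state $(1+wE_{-1})|0\rangle=\exp(wE_{-1})|0\rangle$, where $wE$ is the numerator in (3.1). With $G=\exp(wE/(u-l))$, this state is annihilated by $\widehat{\mathrm{Ad}}(G)\,\mathfrak g[[u-l]]$. By (3.1), this space equals $\widehat{\mathrm{Ad}}(\Psi)\,\mathfrak g[[u-l]]$. So $X^\sharp(u)$ is regular at every integer.

Its correlation functions have polynomial growth and vanish at $i\infty$. By Liouville's theorem they satisfy (2.3), and thus equal the vacuum ones. ∎

### 3.3. The limit $q\to1$

Put $\Lambda_\pm=e^{\pm\pi i/t}\Lambda$, and for real $v$ define
$$\rho(v)=\frac1{1+e^{tv}},\qquad\vartheta(v)=\frac1{2\pi i}\log\frac{1-e^{-v}\Lambda_-}{1-e^{-v}\Lambda_+},$$
with the continuous branch satisfying $\vartheta(+\infty)=0$. Following the eigenvalues of $\Lambda$ gives $\operatorname{tr}\vartheta=0$ and $\vartheta(-\infty)=-\Omega$. Let
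$$\chi(y)=\int_{\mathbb R}\frac{\vartheta(V(v))+\Omega\,\mathbf 1_{v<0}}{y-v}\,dv.\tag{3.3}$$
We use the same letter for its expansion $\sum_{a\ge1}\chi_ay^{-a}\in\widehat{\mathfrak k}$. To a twisted element $Y=Xy^d$ we attach the *scaled mode* $Y^{(h)}=h^d\,\widehat{\mathrm{Ad}}(u^\varpi)(Xu^d)$.

**Proposition 3.3.** *As $h\to0$, the following hold.*

(i) *Every $\mathbb E_V[Y_1^{(h)}\cdots Y_n^{(h)}]$ converges. If all $Y_i$ lie in $\widehat{\mathfrak k}$, the limit is $\langle Y_1\cdots Y_ne^\chi\rangle_\Omega$.*

(ii) $\mathbb E_V[P_j]\to\int_{\mathbb R}v^j\big(\rho(V(v))-\mathbf 1_{v<0}\big)dv$.

*Proof.* We construct the function $\Psi$ of Lemma 3.2. Write $y=hu$ and $w=e^{-V(y)}$.

*Step 1: removing the weights.* Let $G_a(u)=t^{a/t}/\Gamma(1+\frac{u-a}t)$ for $0\le a<t$, with indices read modulo $t$. Let $A=\mathrm{diag}(G_{a-1}/G_a)$. By Stirling's formula, $Au^{-\varpi}$ has an expansion $1+O(1/u)$ away from the negative axis. Conjugation by $A$ multiplies $E_l$ by $A_l=G_l^2/(G_{l-1}G_{l+1})$.

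Put $\kappa=\frac t\pi\sin\frac\pi t$. The recurrence and reflection formulas for $\Gamma$ give
$$W_l=\kappa A_l(l)\quad(l\ge0),\qquad\kappa W_l\lim_{u\to l}\frac{A_l(u)}{(u-l)^2}=1\quad(l<0).$$
Therefore $\Psi=A\widetilde\Psi$ satisfies (3.1) exactly when
$$\Big(1-\frac{\kappa\,e^{-V(hl)}E_l}{u-l}\Big)\widetilde\Psi\quad\text{is holomorphic at each }l\in\mathbb Z.\tag{3.4}$$
For $l\ge0$ this is immediate. For $l<0$, put $v=u-l$ and suppose that $a,a'$ have simple zeros at $v=0$. Then
$$\begin{pmatrix}1&-e/v\\0&1\end{pmatrix}\begin{pmatrix}1/a&0\\0&a'\end{pmatrix}\begin{pmatrix}1&0\\f/v&1\end{pmatrix}$$
is holomorphic if $ef\,aa'/v^2\to1$, which is the second identity above.

*Step 2: a periodic solution.* Put
$$\tau_a(u)=\frac{\sin\frac\pi t(a+1-u)}{\sin\frac\pi t(u-a)},\qquad T=\sum_a\tau_aE_a,\qquad\mathcal N=1+wT.$$
The function $\tau_a$ has residue $\kappa$ at $u\equiv a$ and vanishes at $u\equiv a+1$. So $\mathcal N$ satisfies (3.4). Since $(-T)^t=-1$, we have $\det\mathcal N=1+w^t$. As $\operatorname{Im}u\to\pm\infty$, we have $T=-\Lambda_\pm+O(e^{-2\pi|\operatorname{Im}u|/t})$.

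*Step 3: the model.* Let $L=\Omega\log y+\chi(y)$. Its jump across $\mathbb R$ is $-2\pi i\,\vartheta(V)$. So the two functions $(1-w\Lambda_\pm)^{-1}e^L$, taken for $\pm\operatorname{Im}y>0$, continue each other analytically.

There is a polynomial matrix $Q(y)$ of determinant $1$ with $y^\varpi e^LQ=1+O(1/y)$. Indeed,
$$y^\varpi e^L\,\mathbb C[y]^t=\mathrm{diag}(y,1,\dots,1)\,e^\chi\big(\mathbb C[y]^t\oplus\mathbb Cy^{-1}f\big),\qquad f=(1,\dots,1).$$
This space is complementary to $y^{-1}\mathbb C[[y^{-1}]]^t$, because $e^\chi=1+O(1/y)$ and the first entry of $f$ is nonzero.

*Step 4: the correction.* Let $\Gamma_\pm$ be the curves $\operatorname{Im}y=\pm\frac12(1+|\operatorname{Re}y|)$. The zeros of $1+e^{-ty}$ lie outside the closed region between them. We seek $\widetilde\Psi$ in the form
$$e^LQ\,\mathcal R\,h^\varpi\ \text{ outside this region},\qquad\mathcal N(1-w\Lambda_\pm)^{-1}e^LQ\,\mathcal R\,h^\varpi\ \text{ inside it}.$$
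The matrix $\mathcal R$ must be holomorphic off $\Gamma_\pm$, with jump $(e^LQ)^{-1}\mathcal N(1-w\Lambda_\pm)^{-1}e^LQ$. By Step 2, this jump is analytic, has determinant $1$, and is $1+O(e^{-c(1+|y|)/h})$.

By the small norm theorem for Riemann–Hilbert problems [Dei], there is a bounded solution with $\mathcal R(\infty)=1$. Moreover $\mathcal R-1$ and all coefficients of its expansion at infinity are $O(e^{-c'/h})$.

The resulting $\Psi$ satisfies the hypotheses of Lemma 3.2. The coefficients of $h^\varpi\Psi(y/h)h^{-\varpi}$ converge to those of $y^\varpi e^LQ$.

*Step 5: proof of (i).* Vacuum values are invariant under scaling and under constant conjugation. So the limit $\varphi(Y_1\cdots Y_n)$ exists, and it is the vacuum value of the image of the word under $\widehat{\mathrm{Ad}}((e^LQ)^{-1})$.

By Lemma 2.1, $\widehat{\mathrm{Ad}}(y^\varpi)$ sends elements of negative degree into $\mathfrak g[[y^{-1}]]$. Hence $\varphi$ vanishes if the first letter has negative degree. It also vanishes if the last letter lies in
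$$\widehat{\mathrm{Ad}}(e^LQ)\,\mathfrak g[y]=\widehat{\mathrm{Ad}}(e^\chi)\,\widehat{\mathrm{Ad}}(y^\Omega)\,\mathfrak g[y].$$
By Lemma 2.1 again, $\widehat{\mathrm{Ad}}(y^\Omega)\mathfrak g[y]$ contains all elements of positive degree, and contains $X+(\Omega,X)$ for $X\in\widehat{\mathfrak k}$ of degree $0$. These conditions determine $\varphi$ on words in $\widehat{\mathfrak k}$, and $\langle\,\cdot\,e^\chi\rangle_\Omega$ satisfies them.

*Step 6: proof of (ii).* Apply (3.2) to the Cartan current $\alpha_l(u)$ and take the residue at $l$. This gives
$$\mathbf 1_{l<0}+\mathrm{sg}(l)\,\mathbb E_V[\mathbf 1_{l\in S}]=-\tfrac12\operatorname{res}_{u=l}(\widetilde\Psi'\widetilde\Psi^{-1},\alpha_l).$$
Write $\widetilde\Psi=\mathcal NH$, and use $\mathcal N^{-1}=(1+w^t)^{-1}\sum_{j=0}^{t-1}(-wT)^j$. The diagonal entry $a+1$ of $\mathcal N'\mathcal N^{-1}$ is $\rho(V)(\log w\tau_a)'$. This contributes $\rho(V(hl))$.

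On the diagonal of $\mathcal NH'H^{-1}\mathcal N^{-1}$, poles occur only in terms with a factor $w^j/(1+w^t)$ with $0<j<t$. Near the real axis, $H'H^{-1}$ is $h$ times a function of polynomial growth in $y$. The remaining contribution is therefore $O(he^{-|hl|/2})$. Summing over $l$ proves (ii). ∎

## 4. Closed formula for the volumes

In this section, we prove Theorem 1.2. Let $U$ be the set of indices with $t\mid k_i$, and let $I$ be its complement. Define $x(y)$, $V(y)$ and $P_j^*$ by
$$x(y)=y\exp\Big(-\sum_{j\ge0}P_j^*y^{-j-1}\Big),\quad V(y)=y+\sum_{i\in U}z_i\big[x(y)^{m_i}\big]_+,\quad P_j^*=\int_{\mathbb R}v^j\big(\rho(V(v))-\mathbf 1_{v<0}\big)dv.\tag{4.1}$$
Here $[\ ]_+$ is the polynomial part. Since the $z_i$ are nilpotent, this system has a unique solution, reached by finitely many iterations. Let $\chi$ be given by (3.3) for this $V$, and put $K_i=x(y)^{m_i}B_{k_i}$ for $i\in I$. The $K_i$ commute, since $\operatorname{Res}x^{m'}(x^m)'=0$ when $m+m'$ is a positive integer.

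**Theorem 4.1.** *The limit defining $\mathrm{Vol}(k)$ exists, and*
$$(-1)^rD!\,k_1\cdots k_n\,\mathrm{Vol}(k)=[z_1\cdots z_n]\log\big\langle e^{\sum_Iz_iK_i}\,e^\chi\big\rangle_\Omega.\tag{4.2}$$

*Proof.* In Proposition 3.1, place the operators with $i\in U$ first. Fix the summation indices $a_i$, and put $\gamma_i=e^1_{a_i-k_i}-e^1_{a_i}$. By (2.2), the integrand is
$$\Big\langle\prod_{i\in I}(\psi_{a_i-k_i}\psi_{a_i}^{-1})(u_i)\,\mathbf E_S\Big\rangle\prod_{i\in U}\frac{-1}{k_i}\ \prod_i\pi_{a_i,k_i}(u_i)F_i\ \prod_{i<j}R_{ij},$$
where
$$F_i=\prod_{l\in S,\ l\equiv a_i-k_i}\Big(1-\frac{k_i}{u_i-l}\Big)^{\mathrm{sg}(l)}.$$
Each $R_{ij}$ is a rational function of $u_i-u_j$ that equals $1$ at infinity. For $i\in U$,
$$R_{ij}=1-\frac{k_i\,(e^1_{a_i},\gamma_j)}{u_i-u_j}+O\big((u_i-u_j)^{-2}\big).\tag{4.3}$$

Put $u_i=y_i/h$ and expand in $h$. The functions
$$\eta^a_j=\sum_{l\in S}\mathrm{sg}(l)(hl)^j\big(\mathbf 1_{l\equiv a}-\tfrac1t\big)$$
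are, up to constants, scaled Cartan modes placed at the right end of a word, and $\sum_a\eta^a_j=0$. We have
$$\log F_i=-m_i\sum_jP_jy_i^{-j-1}-hk_i\sum_j\eta_j^{a_i-k_i}y_i^{-j-1}+h\cdot(\text{terms in }P\text{ only})+O(h^2).$$
All coefficients are polynomials in $P$ and $\eta$. Only finitely many terms contribute to the residues, since a word vanishes if an initial segment has negative degree.

Let $x_P(y)=y\exp(-\sum P_jy^{-j-1})$. For $i\in I$, the operator $h^{m_i}O_{k_i}$ is then the scaled mode of $x_P^{m_i}B_{k_i}$, up to $O(h)$.

For $i\in U$, take the residue in $u_i$ and sum over $a_i$, including the factors $R_{ij}$ with $j\in I$. The terms linear in $\eta$ and the first order terms of (4.3) cancel in this sum. So $h^{m_i}O_{k_i}$ contributes
$$-h^{-1}\frac{\operatorname{Res}x_P^{m_i}}{m_i}+(\text{a polynomial in }P)+O(h).$$
For $i,j\in U$ we have $\gamma_j=0$, so $R_{ij}-1=O(h^2)$. Expand $\prod(1+(R_{ij}-1))$ as a sum over graphs on $U$. A connected graph with $\ell\ge2$ vertices contributes $O(h^{\ell-2})$, and for $\ell=2$ its leading term depends only on $P$.

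Consequently, summing over subsets of $U$ with weights $-z_ih^{m_i}$ produces the factor
$$\exp\big(-\Phi(P)/h+\Phi_1(P)+O(h)\big),\qquad\Phi=-\sum_{i\in U}\frac{z_i}{m_i}\operatorname{Res}x_P^{m_i},$$
where $\Phi_1$ is a polynomial in $P$ alone. Note that $\sum_j(\partial\Phi/\partial P_j)y^j=\sum_Uz_i[x_P^{m_i}]_+$.

Next sum over subsets of $I$ with weights $z_ih^{m_i}$, and divide by the term of the empty subset of $I$. By Lemma 4.2 below and Proposition 3.3, the ratio tends to $\langle e^{\sum z_iK_i}e^\chi\rangle_\Omega$. By (2.1), the coefficient of $z_1\cdots z_n$ in the logarithm of this ratio is $(-1)^rk_1\cdots k_n\,h^DZ_k(e^{-h})$.

Finally $N_k(d)\ge0$, so Karamata's Tauberian theorem gives $\lim h^DZ_k(e^{-h})=D!\,\mathrm{Vol}(k)$. ∎

It remains to prove the lemma used in this argument.

**Lemma 4.2.** *Let $\Phi$ be as above, let $f$ be a polynomial, and let $\mathcal W$ be a word in scaled modes. With $V$ and $P^*$ as in (4.1),*
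$$\frac{\mathbb E_y[e^{-\Phi(P)/h}f(P)\,\mathcal W]}{\mathbb E_y[e^{-\Phi(P)/h}]}\longrightarrow f(P^*)\lim_{h\to0}\mathbb E_V[\mathcal W].$$

*Proof.* Solve $V_h=y+\sum_j(\partial\Phi/\partial P_j)(P^h)y^j$ and $P^h=\mathbb E_{V_h}[P]$ by iteration. By Proposition 3.3(ii), $(V_h,P^h)\to(V,P^*)$. The ratio equals
$$\frac{\mathbb E_{V_h}[e^{-\Phi_2/h}f(P)\mathcal W]}{\mathbb E_{V_h}[e^{-\Phi_2/h}]},$$
where $\Phi_2$ collects the terms of order at least two in the expansion of $\Phi$ in $\xi=P-P^h$.

Adding $P_j$ to a joint cumulant amounts to applying $-h\,\partial/\partial\sigma_j$, where $\sigma_j$ is the coefficient of $y^j$ in $V$. Proposition 3.3 holds for all nilpotent $\sigma$, so it applies to these derivatives. Thus cumulants of $\ell$ variables $\xi$ are $O(h^{\ell-1})$, and their joint cumulants with $\mathcal W$ are $O(h^\ell)$.

It follows that a monomial of degree $\ell$ in $\xi$ has expectation $O(h^{\ell/2})$. Its product with $\mathcal W-\mathbb E_{V_h}\mathcal W$ has expectation $O(h^{(\ell+1)/2})$. Since $\Phi_2$ is nilpotent, the denominator and its inverse are bounded. Hence the ratio is $f(P^h)\,\mathbb E_{V_h}[\mathcal W]+O(h^{1/2})$. ∎

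## 5. Applications

### 5.1. The large genus asymptotics

In this subsection, we estimate (4.2). The letter $C$ denotes absolute constants.

**Theorem 5.1.** *If $n_-\le g^{1/(t+1)}$, then*
$$D\,k_1\cdots k_n\mathrm{Vol}(k)=\frac2\pi\sin\frac\pi t+O\big(g^{-1/(t+1)}\big).$$
*If $n_-$ is bounded, the error is $O(1/g)$.*

We first record the moments that occur. Let $\mathcal I_\vartheta(\nu,s)=\int v^{\nu-1}\vartheta^{(s)}(v)\,dv$ for $\nu\ge1$, and define $\mathcal I_\rho$ in the same way. For $s=0$ we subtract the step functions as in (3.3) and (4.1). Both moments vanish for $\nu<s$. For $\nu\ge s$, integration by parts and expansion in $e^{-|v|}$ give
$$\mathcal I_\vartheta(\nu,s)=(-1)^s\frac{(\nu-1)!}\pi\sum_{l\ne0}\frac{\sin(\pi l/t)}{l^{\nu-s+1}}\Lambda^l,\qquad|\mathcal I_\rho(\nu,s)|\le2(\nu-1)!\,t^{s-\nu}.\tag{5.1}$$
The sum is taken symmetrically. In particular, for $-t/2<j\le t/2$ with $j\neq0$, the coefficient of $\Lambda^j$ in $\mathcal I_\vartheta(\nu,s)$ is at most $C(\nu-1)!\,|j|^{s-\nu}$.

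Write $x^m=\sum_ec_{m,e}y^{m-e}$ and $m(T)=\sum_{i\in T}m_i$. Put $\varepsilon=1.02\,\mathrm e/D$, with $\mathrm e=\exp1$, and use the submultiplicative norm
$$\Big\|\sum a_Tz_T\Big\|=\sum|a_T|\,\varepsilon^{m(T)}.$$
Monomials $z_T$ of $P_j^*$ with $j+1+m(T)>D$ do not affect (4.2), and we discard them. With $\beta=\sum_j\varepsilon^{j+1}\|P^*_j\|$ we have
$$\sum_{e\ge1}\varepsilon^e\|c_{m,e}\|\le\exp(m\beta)-1.\tag{5.2}$$

**Lemma 5.2.** *We have $\beta=O(D^{-2})$.*

*Proof.* First, $P_0^*=0$. Indeed, let $d\mu=-d\rho(V(v))$. Then $x'/x=\int d\mu(v)/(y-v)$, so
$$\int[x^{m_i}]_+\,d\mu=\operatorname{Res}x^{m_i-1}x'=0.$$
Hence $P_0^*=\int v\,d\mu=\int V\,d\mu=0$, the last because $\rho'$ is even.

Now iterate (4.1) for $j\ge1$, starting from $0$. Suppose that the current iterate has $D\beta\le1$. In the next one, a subset $U'\subset U$ and monomials $c_{m_i,e_i}y^{m_i-e_i}$ for $i\in U'$ contribute the moment $\mathcal I_\rho(\nu,|U'|)$, where
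$$\nu=j+1+\sum_{U'}(m_i-e_i)\le D.$$
Since $j\ge1$, we have $\sum_{U'}(m_i-e_i)\le\nu-2$. So for any $b_\nu\in(0,1]$, the next value of $\beta$ is at most
$$\sum_{\nu=2}^D2\varepsilon^\nu(\nu-1)!\,t^{-\nu}\,b_\nu^{2-\nu}\prod_{i\in U}\Big(1+t\,b_\nu^{m_i}+t\big(\exp(m_i\beta)-1\big)\Big).$$
Here $m_i\ge2$ and $|U|\le D/2$. With $b_\nu^2=\nu/(tD)$, the product is at most $C\mathrm e^{\nu/2}$. By Stirling's formula the sum is at most
$$C\sum_{\nu=2}^D\frac\nu D\Big(\frac{1.02^2\,\mathrm e\,\nu}{tD}\Big)^{\nu/2}.$$
This is $O(D^{-2})$, because $1.02^2\,\mathrm e<3\le t$. For large $D$ the hypothesis $D\beta\le1$ therefore persists. ∎

Let $\varkappa$ denote the cumulants of $\langle\ \rangle_\Omega$, with subwords kept in their original order. Fix a norm $|\cdot|$ on $\mathfrak g$.

**Lemma 5.3.** *Let $N\ge2$. The cumulant $\varkappa(X_1y^{d_1},\dots,X_Ny^{d_N})$ vanishes unless $\sum d_b=0$ and all partial sums $d_1+\dots+d_b$ are nonnegative. Its absolute value is at most $C^N(N-1)!\,(1+|d_N|)\prod|X_b|$.*

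*Proof.* If $d_1<0$, the cumulant vanishes by (2.4). Otherwise commute the first letter to the right. This writes the cumulant as a sum of $N-1$ cumulants, in each of which the first letter is bracketed into a later one. Central terms contribute only when $N=2$, and are then at most $C|d_2||X_1||X_2|$. Each step can only increase the degree of the last letter, and that degree is at most $0$ in every nonzero term. Induction gives both claims. ∎

*Proof of Theorem 5.1.* We have $D\asymp g$, since every zero has $m_i\ge1+1/t$. We measure errors in (4.2) relative to $(D-1)!\asymp(D/\mathrm e)^DD^{-1/2}$.

*Step 1: expansion.* Split $\sum z_iK_i=K_++K_-$ according to the sign of the degree. By (2.4), the logarithm in (4.2) equals
$$\tfrac12[K_+,K_-]+\sum_{N\ge1}\frac1{N!}\varkappa(\chi^K,\dots,\chi^K),\qquad\chi^K=\exp(\operatorname{ad}K_+)\chi.$$
The first term is a scalar, and it contributes only if $|I|=2$. By (5.2), its contribution is at most $CD\varepsilon^{-D}$, which is exponentially small relative to $(D-1)!$.

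For $0<j<t$, the element $\Lambda^j$ is a sum of $t$ monomials, each containing $j$ symbols $\psi_a$. The operator $\operatorname{ad}B_k$ replaces one $\psi_a$ by $\psi_{a-k}$. For $\Lambda^{-j}$, it replaces one $\psi_a^{-1}$ by $-\psi^{-1}_{a+k}$. Thus applying $s$ operators $\operatorname{ad}B_{k_i}$ to $\Lambda^j$ gives an element of norm at most $C|j|^s$. No central terms arise, because the $e^0$-component of the degree is never divisible by $t$.

Expand each of the $N$ arguments $\chi^K$, which we call *blocks*. A term is specified by the following data:

- a set $T\subset U$ of indices whose $z_i$ are supplied by the coefficients $c_{m,e}$;
- for each $i\notin T$, a block $b(i)$ and a monomial $c_{m_i,e_i}y^{m_i'}$, where $m_i'=m_i-e_i\ge0$;
- for each block $b$, a power $\Lambda^{j_b}$ with $1\le|j_b|\le t/2$, and a mode $y^{-a_b}$.

Put $R=\{i:e_i>0\}$, which contains no pole, and $\mathsf c=[z_T]\prod_{i\in R}c_{m_i,e_i}$. Block $b$ involves a moment $\mathcal I_\vartheta(\nu_b,\cdot)$ and has degree $d_b$, where
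$$\nu_b=a_b+\sum_{i\in U,\ b(i)=b}m_i',\qquad d_b=\sum_{b(i)=b}m_i'-\nu_b.$$
In a nonzero term, $D':=\sum\nu_b$ equals $D-m(T)-\sum e_i$.

*Step 2: the main term.* Take $N=1$, $R=\emptyset$ and $j_1=\pm1$. Then $T=\emptyset$ and the moment is $\mathcal I_\vartheta(D,r)$. Since $\sum_Ik_i\equiv0\bmod t$, the operators $\operatorname{ad}B_{k_i}$ together fix $\Lambda$ and multiply $\Lambda^{-1}$ by $(-1)^{n-r}$. Also $-(\Omega,\Lambda^{\pm1})=1$, and $D-n$ is even. By (5.1), these two terms sum to
$$(-1)^r(D-1)!\,\frac2\pi\sin\frac\pi t\,\big(1+O(2^{-D/2})\big).$$

*Step 3: a bound for all terms.* Put
$$\omega_b=\Big(\frac{\nu_b}{|j_b|D}\Big)^{1/(t+1)}.$$
The modes $\Lambda^jy^{-a}$ commute. So, after summing over the positions of the indices in $I$, we may arrange the blocks in any order. We choose $\omega_1\ge\dots\ge\omega_N$.

By Lemma 5.3 and summation by parts, a nonzero term satisfies $\prod\omega_b^{td_b}\ge1$. Also $|d_N|\le\nu_N\le3\min\nu_b$. Put $\nu_*=\min\nu_b$ if $N\ge2$, and $\nu_*=1$ if $N=1$. Including its factor $1/N!$, the term is at most
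$$C^N\nu_*\,|\mathsf c|\prod_b(\nu_b-1)!\,|j_b|^{-\nu_b}\prod_{i\notin T}|j_{b(i)}|.\tag{5.3}$$

Multiply (5.3) by $\prod\omega_b^{td_b}$ and sum over all maps $b(\cdot)$, keeping $\nu_b$, $j_b$, $T$ and the $e_i$ fixed. Index $i$ gives the factor $\sum_b|j_b|\omega_b^{tm_i'}$, which we bound in three cases:

- For a zero not in $R$, we have $tm_i'\ge t+1$, so the factor is at most $\sum\nu_b/D\le1$.
- For a pole, it is at most $\sum|j_b|\omega_b$.
- For $i\in R$, it is at most $3N$.

By Stirling's formula, the sum relative to $(D-1)!$ is at most
$$C^N\,1.02^{D'-D}D^{1/2}\,\nu_*\prod_b\nu_b^{-1/2}\omega_b^{\nu_b}\cdot\Big(\sum_b|j_b|\omega_b\Big)^{n_-}\cdot(3N)^{|R|}\varepsilon^{D-D'}|\mathsf c|.\tag{5.4}$$
By (5.2) and Lemma 5.2, the last factor $(3N)^{|R|}\varepsilon^{D-D'}|\mathsf c|$ sums over $T$ and the $e_i$ to at most $\exp(6ND\beta)$. This is bounded, since $N\le D$. The part with $R\ne\emptyset$ sums to at most $CN/D$.

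*Step 4: summation.* Suppose first that $\omega_b^{t+1}\le1/2$ for all $b$. Then $1.02^{D'-D}\prod\omega_b^{\nu_b/2}$ is exponentially small in $D$, while the factor from the poles is at most $(3D)^{n_-}=\mathrm e^{o(D)}$. The sum of $\nu_b\omega_b^{\nu_b/2}$ over one block tends to $0$, so the sum over $N$ converges. These terms are exponentially small in total.

In all other terms, $|j_1|=1$ and $\nu_1>D/2$. Then $D^{1/2}\nu_1^{-1/2}\le\sqrt2$. Since $n_-\le D^{1/(t+1)}$, the factor from the poles is at most $\prod_{b\ge2}\exp(3\nu_b^{1/(t+1)})$. The size $\nu_1$ is determined by the other data. So each block $b\ge2$ contributes to (5.4) a factor at most $Cf(\nu_b)$, where
$$f(\nu)=\nu\exp\big(3\nu^{1/(t+1)}\big)\Big(\frac\nu D\Big)^{\nu/(t+1)}.$$
For each fixed $s\ge1$,
$$\sum_{s\le\nu\le D/2}f(\nu)=O\big(D^{-s/(t+1)}\big).$$
Hence the terms with $N\ge2$ sum to $O(D^{-1/(t+1)})$, and the terms with $R\neq\emptyset$ sum to $O(1/D)$. Together with Step 2, this proves the first claim.

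For the second claim, let $s=D-\nu_1$ and $R=\emptyset$. The terms with $s\ge t+1$ sum to $O(1/D)$ by the same estimate. Let $1\le s\le t$. Since $d_1\ge0$, the indices outside the first block have total weight at most $s$, so at most $s-1$ of them are zeros. For bounded $n_-$ there are $O(D^{s-1})$ such terms. By (5.3), each is $O((D-s-1)!)$. Their sum is $O((D-1)!/D)$. ∎

### 5.2. The rationality of the volumes

**Corollary 5.4.** *We have $\mathrm{Vol}(k)\in\mathbb Q\cdot\theta^{D-r}$, where $\theta=\pi\cot(\pi/t)$.*

*Proof.* Differentiating the partial fraction expansion of $1/\sin$ shows that the coefficient of $\Lambda^j$ in (5.1) is $\pi^{\nu-s}$ times a rational polynomial in $\cot(\pi j/t)$ of the parity of $\nu-s$. For $t=3,4,6$ this lies in $\mathbb Q\theta^{\nu-s}$. The moment $\mathcal I_\rho(\nu,s)$ is a rational multiple of $\pi^{\nu-s}$ and vanishes for odd $\nu-s$, so it also lies in $\mathbb Q\theta^{\nu-s}$.

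By induction, the coefficients of $z_T$ in $P_{a-1}^*$ and in $\chi_a$ are $\theta^{a+m(T)-|T|}$ times rational quantities. The functional $\langle\ \rangle_\Omega$ is defined over $\mathbb Q$ and vanishes on words of nonzero degree. The claim follows from (4.2). ∎

### 5.3. Two examples for $t=3$

When $r=0$, formulas (4.1) and (5.1) give
$$P_1^*=\frac{\pi^2}{54},\qquad\chi_1=\frac{\sqrt3\,\pi}{27}(\Lambda-\Lambda^{-1}),\qquad\chi_2=\frac{5\pi^2}{162}(\Lambda+\Lambda^{-1}).$$

**Example 5.5.** For $k=(1,1,1)$, formula (4.2) reads
$$\mathrm{Vol}(k)=-\big(\Omega,(\operatorname{ad}B_1)^3\chi_1\big)=\frac{2\pi}{9\sqrt3}.$$
Directly, these covers are given by the nonzero Eisenstein integers divisible by $\sqrt{-3}$, taken up to cube roots of unity, and the degree is the norm. Counting them gives the same value.

**Example 5.6.** For $k=(4,2)$, the terms of (4.2) with $N=0,1,2$ blocks are $-4\pi^2/81$, $5\pi^2/81$ and $-\pi^2/81$. Their sum is zero, as it must be: no cubic differential on a torus has just one simple zero and one simple pole.
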